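\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{main}{Theorem}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\av}{\operatorname*{av}}
\newcommand{\TO}{\mathcal{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{\Large Existence of a Kosterlitz--Thouless phase in the $S=\frac12$ XY model\\ via reflection positivity and random loops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the spin-$\frac12$ XY model on the square lattice, equivalently hard-core bosons at half filling. We prove that at all sufficiently low positive temperatures the two-point function decays no faster than the inverse distance. The model therefore has a Berezinskii--Kosterlitz--Thouless transition. Reflection positivity gives an infrared bound for nonlinear functions of weakly measured spins, and this bound is iterated over a sequence of length scales. A random loop model converts the outcome into a bound on the two-point function.
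\end{abstract}

\section{Introduction}
\subsection{Historical setting}

Two-dimensional magnets with short-range interactions do not break a continuous symmetry at positive temperature \cite{MW}. Berezinskii \cite{Be} and Kosterlitz and Thouless \cite{KT} predicted that an abelian symmetry nevertheless produces a transition, from exponential to power-law decay of correlations. Fr\"ohlich and Spencer \cite{FS} proved this for the classical XY model. New proofs \cite{EL,AHPS} came from the delocalisation theorem of Lammers \cite{La}, and a recent preprint treats the critical point \cite{OA}. The proofs in \cite{FS,EL,AHPS} use a dual height function, together with either its nearly Gaussian form or planarity and monotonicity in the couplings.

The basic quantum example is the spin-$\frac12$ XY model. Dyson, Lieb and Simon \cite{DLS} proved long-range order at low temperature for $d\geq3$. Kennedy, Lieb and Shastry \cite{KLS} proved it in the ground state for $d=2$; see \cite{CW} for the recent analogue for the Heisenberg antiferromagnet. At positive temperature in $d=2$ power-law \emph{upper} bounds are known \cite{KoT,BFU}, and simulations show the transition clearly \cite{DM,HK}. We know of no earlier proof that exponential decay fails at some positive temperature. The classical methods do not carry over, since the world lines live on the non-planar set $\ZZ^2\times[0,\beta]$ and the model has no semiclassical parameter.

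Our starting point is the work of Lees \cite{L} on N\'eel order in the spin-1 bilinear-biquadratic model. There, reflection positivity leads to many-spin correlations that are hard to estimate as operators. They are controlled by passing to a probabilistic representation, in which they are bounded by the probability that two points lie on one loop. We apply this idea to correlations of arbitrarily many spins.

\subsection{Main result}

Let $\sigma^1,\sigma^2,\sigma^3$ be the Pauli matrices. On the torus $\Lambda=(\ZZ/L\ZZ)^2$, with $L$ even and nearest neighbour edge set $\mathcal E$, the Hamiltonian is
\begin{equation}
H=-\sum_{\{x,y\}\in\mathcal E}\big(\sigma^1_x\sigma^1_y+\sigma^3_x\sigma^3_y\big).
\end{equation}

\begin{main}
There is $\beta_0<\infty$ such that for every $\beta\geq\beta_0$ and every odd $R\geq1$,
\begin{equation}
\liminf_{L\to\infty}\,\langle\sigma^1_0\sigma^1_{Re_1}\rangle_{\Lambda,\beta}\geq\frac1{24\beta R}.
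\end{equation}
\end{main}

For $\beta<\frac18$ the decay is exponential (Lemma \ref{simon}). With \cite{KoT,BFU}, the theorem places the low temperature correlation between two power laws. The full statement, Theorem \ref{thm}, also shows that the magnetic susceptibility is infinite. We do not obtain the true decay exponent or a useful value of $\beta_0$.

The proof has three new ingredients. First, a weak measurement of each spin, spread over a short interval of imaginary time, produces classical planar spins with a positive joint law. Second, these spins satisfy an infrared bound for every bounded function of two adjacent columns that is odd under their exchange. Third, we define the phase of an arbitrarily long column segment from the data on that column alone, discarding the effect of bound vortex pairs. This phase changes so slowly from column to column that exponential decay is impossible. The hierarchy of neutral defects is in the spirit of \cite{FS} and of G\'acs's treatment of sparse errors \cite{Ga}.

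Sections \ref{sec loops} and \ref{sec model} introduce the loop model and the spin system, and Section \ref{sec rep} relates them. Section \ref{sec measured} contains the measurement and the infrared bound. Section \ref{sec local} proves order at the length $\beta^2$. The induction over scales and the proof of the theorem are in Section \ref{sec KT}.

\section{The random loop model}\label{sec loops}

We use the model of Ueltschi \cite{U}, which combines those of T\'oth \cite{T} and of Aizenman and Nachtergaele \cite{AN}. Place two independent Poisson processes of rate one on $\mathcal E\times[0,\beta]$, called crosses and double bars. Time is periodic. A trajectory runs along $\{x\}\times[0,\beta]$ until it meets an event on an edge $\{x,y\}$, where it jumps to $y$. It keeps its direction at a cross and reverses it at a double bar. A realisation $\omega$ thus divides $\Lambda\times[0,\beta]$ into a set $\mathcal L(\omega)$ of loops.

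Let $\mathbb P$ be the Poisson law reweighted by $2^{|\mathcal L(\omega)|}$ and normalised. Put
\begin{equation}
G(x,s;y,t)=\mathbb P\big((x,s)\text{ and }(y,t)\text{ lie on the same loop}\big).
\end{equation}
Distances are taken in the maximum norm, and $B(p,R)$ is the square of radius $R$ about $p$. Define
\begin{equation}
\mathcal S_L(R)=\sum_{\substack{\{y,y'\}\in\mathcal E\\ y\in B(0,R),\ y'\notin B(0,R)}}\int_0^\beta\big(G(0,0;y,t)+G(0,0;y',t)\big)\dd t .
\end{equation}

\section{The spin-$\frac12$ XY model}\label{sec model}

Write $Z=\Tr e^{-\beta H}$, $\sigma_x=(\sigma^1_x,\sigma^3_x)$ and $\sigma^a(h)=\sum_xh_x\sigma^a_x$. The index $a$ always lies in $\{1,3\}$, so these matrices are real and symmetric. The constants $c,C>0$ are absolute and may change from line to line.

A \emph{monomial} is a formal product of symbols $\sigma^a_x(t)$. An \emph{insertion} $P$ is an absolutely convergent real linear combination, or integral, of monomials. We write $\|P\|$ for the total absolute mass of its coefficients. With $\TO$ denoting time ordering, put
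\[
\langle P\rangle=Z^{-1}\Tr\TO\big[Pe^{-\int_0^\beta H\dd t}\big].
\]
In our insertions non-commuting factors have equal times only on a null set.

We use three known facts. The first is Gaussian domination \cite{DLS}: if $h$ is real and $\sum_xh_x=0$, then
\begin{equation}\label{GD}
\Tr e^{-\beta(H-\sigma^a(h))}\leq Ze^{\beta\mathcal D(h)/2},\qquad\mathcal D(h)=(h,(-\Delta)^{-1}h).
\end{equation}
Recall that $\mathcal D(h)$ is the least value of $\sum_e\theta_e^2$ over flows $\theta$ with divergence $h$.

The second is the Lee--Yang theorem of Suzuki and Fisher \cite{SF}: the even entire function
\[
Z(h)=\Tr e^{-\beta(H-h\sum_x\sigma^1_x)},\qquad h\in\mathbb C,
\]
has only purely imaginary zeros.

The third follows from Trotter's formula and H\"older's inequality for traces. If $A_t$ is a piecewise continuous family of matrices with Hermitian parts $\operatorname{Re}A_t$, then
\begin{equation}\label{holder}
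\Big|\Tr\TO\big[Pe^{\int_0^\beta A_t\dd t}\big]\Big|\leq\|P\|\exp\Big(\frac1\beta\int_0^\beta\log\Tr e^{\beta\operatorname{Re}A_t}\,\dd t\Big).
\end{equation}

\section{The random loop representation}\label{sec rep}

\begin{proposition}\label{loops}
\begin{description}
\item[(a)] $\langle\sigma^a_x(s)\sigma^a_y(t)\rangle=G(x,s;y,t)$, and every monomial in $\sigma^1$ alone has nonnegative expectation.
\item[(b)] If $P$ and $P'$ are monomials of odd degree, then $|\langle PP'\rangle|\leq\sum G(x,s;y,t)$, where $(x,s)$ runs over the points of $P$ and $(y,t)$ over those of $P'$.
\end{description}
\end{proposition}

\begin{proof}
On an edge, $1+\sigma_x\cdot\sigma_y=\sum_{i,j}|ij\rangle\langle ji|+\sum_{i,j}|ii\rangle\langle jj|$. The two terms give the crosses and the double bars in the Poisson expansion of $e^{-\beta H}$ \cite{U}. For a given realisation the trace factorises over loops. The expectation of a monomial is therefore the $\mathbb P$-average of a product over loops, each factor being half the trace of the product of the matrices met along that loop.

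Each factor is $0$ or $\pm1$. It is $0$ when the loop meets an odd number of matrices. This gives (a). In (b) the product vanishes unless some loop contains a point of $P$ and a point of $P'$.
\end{proof}

The next lemma is an inequality of Simon type \cite{Si}. We derive it from a Ward identity, as Aizenman and Simon did for classical spins \cite{AS}, and from the duplication method of Gallavotti \cite{Gal,BLU}.

\begin{lemma}\label{simon}
If $0\leq R<L/2-1$ and $\mathcal S_L(R)\leq1$, then $G(x,s;y,t)\leq\mathcal S_L(R)^{\lfloor\|x-y\|/(R+1)\rfloor}$. Moreover $\mathcal S_L(0)\leq8\beta$.
\end{lemma}

\begin{proof}
Take a second copy $\tilde\sigma$ of the system and put $X^\pm=\sigma^1\pm\tilde\sigma^1$ and $Y^\pm=\tilde\sigma^3\pm\sigma^3$ at each site. These four matrices have nonnegative entries in the basis
\[
|{+}{+}\rangle+|{-}{-}\rangle,\quad|{+}{-}\rangle+|{-}{+}\rangle,\quad|{+}{+}\rangle-|{-}{-}\rangle,\quad|{-}{+}\rangle-|{+}{-}\rangle.
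\]
Minus the duplicated Hamiltonian is a polynomial in them with positive coefficients. Hence $\langle X^+_1X^\pm_2Y^+_3Y^\pm_4\rangle\geq0$ for any four space-time points. Expanding, with both signs equal, gives
\begin{equation}\label{fourpoint}
|\langle\sigma^1_1\sigma^1_2\sigma^3_3\sigma^3_4\rangle|\leq G(1;2)\,G(3;4).
\end{equation}
Let $y\notin B(x,R)$. Rotating the spins in $B(x,R)$ about the second axis preserves the trace. Differentiating in the angle, with the insertion $\sigma^3_x(s)\sigma^1_y(t)$, gives
\[
G(x,s;y,t)=\sum_{\{w,w'\}}\int_0^\beta\big\langle\sigma^3_x(s)\sigma^1_y(t)\,(\sigma^3_w\sigma^1_{w'}-\sigma^1_w\sigma^3_{w'})(t')\big\rangle\dd t',
\]
where the sum is over edges with $w\in B(x,R)$ and $w'\notin B(x,R)$. By \eqref{fourpoint} the right side is at most $\mathcal S_L(R)$ times the supremum of $G(w,t';y,t)$ over $w\in B(x,R+1)$ and $t'$. Iterate this bound. The last claim follows from $G\leq1$.
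\end{proof}

\section{Measured spin configurations}\label{sec measured}

\subsection{The measurement}

For $\delta>0$ define the insertions $m_x=\frac1{2\delta}\int_{-\delta}^\delta\sigma_x(t)\dd t$. The following proof is Dobrushin's induction for polymer models \cite{Do}, carried out in the operator order. See \cite{BLMT} for a related result at high temperature.

\begin{lemma}\label{positive}
There is an absolute $\delta\in(0,\frac1{10})$ with the following property. Partition $\Lambda$ into single sites and neighbouring pairs. To each part attach a real polynomial $q$ in the $m_x$ and $\sigma_x(0)$ of its sites, of degree at most one in each vector $\sigma_x(0)$, with $\|q\|\leq20\delta$. Then
\[
\TO\Big[e^{-\int_{-\delta}^\delta H\dd t}\prod(1+q)\Big]\geq0.
\]
\end{lemma}

\begin{proof}
Call each $q$, and each $\exp(\int_{-\delta}^\delta\sigma_x\cdot\sigma_y\,\dd t)-1$ with $\{x,y\}\in\mathcal E$, a link. A link has norm at most $20\delta$, and a site belongs to at most five links. For a connected set $\gamma$ of $j$ links, let $w_\gamma$ be their time-ordered product and $\bar\gamma$ their set of sites. Then $\|w_\gamma\|\leq(20\delta)^j$, and the symmetry $t\mapsto-t$ shows that $w_\gamma$ is Hermitian. At most $C^j$ such sets contain a given site $x$. So for small $\delta$ we have $\sum_{\bar\gamma\ni x}2^{|\bar\gamma|}\|w_\gamma\|\leq\frac12$.

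For $S\subset\Lambda$ let $\Xi_S$ be the time-ordered product of $1+\text{link}$ over the links inside $S$. Then
\[
\Xi_S=\Xi_{S\setminus x}+\sum_{x\in\bar\gamma\subset S}w_\gamma\otimes\Xi_{S\setminus\bar\gamma}.
\]
We claim that $\Xi_S\geq\frac12\Xi_{S\setminus x}\geq0$. If this holds for smaller sets, then $0\leq\Xi_{S\setminus\bar\gamma}\leq2^{|\bar\gamma|}\Xi_{S\setminus x}$. The sum is then at least $-\frac12\Xi_{S\setminus x}$, which proves the claim for $S$.
\end{proof}

Fix this $\delta$. A \emph{measured configuration} assigns two vectors $n_x,n'_x\in\{\pm e_1,\pm e_2\}$ to each site. Write $\av$ for the uniform average over configurations. For a real function $F$ of the configuration put
\begin{equation}
P_F=\av F(n,n')\prod_x(1+\delta n_x\cdot m_x)(1+\delta n'_x\cdot\sigma_x(0)),\qquad
K_F=\TO\big[P_Fe^{-\int_{-\delta}^\delta H\dd t}\big].
\end{equation}
By Lemma \ref{positive}, $F\geq0$ implies $K_F\geq0$. Hence $\EE F=\langle P_F\rangle$ defines a probability law, invariant under the symmetries of the torus. If $F$ depends only on $n'$, then $P_F$ is the ordinary operator
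\[
\hat F=\av F(n')\prod_x(1+\delta n'_x\cdot\sigma_x)
\]
inserted at time zero. The map $F\mapsto\hat F$ is positive and unital. The variables $n$ are needed for Proposition \ref{IRB}, and the variables $n'$ for Lemma \ref{slow}.

\subsection{Reflection positivity}

A \emph{cut} is the set of edges between two adjacent columns. Let $\mathcal F$ be the symmetric Fock space over $L^2(\text{cut}\times\{1,3\}\times[0,\beta])$. For an insertion $P$ in a vertical strip, let $T(P)$ be the operator on $\mathcal F$ whose kernel from the $i$-particle space to the $j$-particle space is
\[
(i!\,j!)^{-1/2}\Tr_{\rm strip}\TO\Big[P\,\sigma(\xi_1)\cdots\sigma(\xi_i)\,\sigma(\xi'_1)\cdots\sigma(\xi'_j)\,e^{-\int_0^\beta H_{\rm strip}\dd t}\Big].
\]
Here each $\xi$ specifies a site, component and time in the leftmost column, and each $\xi'$ does so in the rightmost column. The trace is bounded uniformly in $i$ and $j$. Thus $T(P)$ is Hilbert--Schmidt, and stays so after multiplication by polynomials in creation and annihilation operators.

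Divide the torus into strips and expand the exponential in the edges between them. This gives
\begin{equation}\label{transfer}
Z\langle P_1\cdots P_j\rangle=\Tr T(P_j)\cdots T(P_1).
\end{equation}
The kernels are real, so the mirror image of $P$ has the operator $T(P)^*$. This is reflection positivity, and it holds for horizontal strips too.

For insertions $P,P'$ in column $0$, let $c_{P,P'}(j)$ be the expectation of $P$ times the translate of $P'$ by $je_1$. The Cauchy--Schwarz inequality for the two halves of the torus gives $c_{P,P}(2i+1)\geq0$ and
\begin{equation}\label{CS}
c_{P,P'}(i+j+1)^2\leq c_{P,P}(2i+1)\,c_{P',P'}(2j+1),\qquad0\leq i,j<L/2.
\end{equation}
In particular $c_{P,P}$ is log-convex along the odd integers.

\emph{From now until Section \ref{sec proof} we take $L$ to be a factorial. It is as large as needed once $\beta$ and the finitely many lengths under discussion have been fixed.} The sides of all rectangles then divide $L/2$.

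Let $P$ be an insertion in a rectangle $D$. Its \emph{dissemination} $P^\#$ is the product of its $L^2/|D|$ images under repeated reflection in the sides of $D$. Put $z_D(P)=\langle P^\#\rangle^{|D|/L^2}$. Apply H\"older's inequality to \eqref{transfer}, with exponent $L/w$ for a strip of width $w$, in each of the two directions. This gives the chessboard estimate \cite{FILS}: a product of insertions in distinct tiles has expectation at most the product of their values of $z_D$. Expanding $(P+P')^\#$ then shows that $z_D$ is a seminorm. The same use of H\"older's inequality gives
\begin{equation}\label{split}
z_D(P_1P_2)\leq z_{D_1}(P_1)\,z_{D_2}(P_2)
\end{equation}
when a line divides $D$ into $D_1$ and $D_2$, and $P_i$ lies in $D_i$.

We shall also repeat the measurement at $\nu$ equally spaced times. Here $\nu\in\{1,N\}$, where $N$ is an integer fixed in Lemma \ref{rough}, and $\beta>N$. \emph{The constants $c,C$ never depend on $N$.} For a function $F\geq0$ of the configuration in $D$, let $P_F^{(i)}$ be $P_F$ shifted in time by $i\beta/\nu$. Define the \emph{weight}
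\begin{equation}
[F]_\nu=z_D\big(P_F^{(1)}\cdots P_F^{(\nu)}\big)^{1/\nu},\qquad[F]=[F]_1.
\end{equation}
Events are identified with their indicator functions.

\begin{lemma}\label{weights}
\begin{description}
\item[(a)] The weight is monotone, homogeneous and subadditive, with $[1]_\nu=1$ and $\EE F\leq[F]$. If $\theta_i\geq0$ and $\sum\theta_i\leq1$, then $[\prod F_i^{\theta_i}]_\nu\leq\prod[F_i]_\nu^{\theta_i}$.
\item[(b)] If the $F_i$ lie in subrectangles that can be separated by successive straight cuts, then $[\prod F_i]_\nu\leq\prod[F_i]_\nu$. In particular, enlarging the rectangle does not increase a weight.
\item[(c)] For an event $A$ and $0\leq s\leq1$, we have $[A]_\nu^\nu\leq[A]$ and $[1+sA]_\nu^\nu\leq1+2^\nu s[A]$.
\item[(d)] If an event in $D$ has weight $[A]=\alpha$ in the concentric rectangle with sides nine times as long, then $[A]\leq\alpha^{1/81}$ in $D$.
\end{description}
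\end{lemma}

\begin{proof}
Let $M=e^{-\beta H/\nu}$ and $V_F=e^{\delta H}K_{F^\#}e^{\delta H}\geq0$, so that $V_1=1$. Then
\[
[F]_\nu^{\nu L^2/|D|}=Z^{-1}\Tr(M^{1/2}V_FM^{1/2})^\nu,
\]
which is monotone in $F$. H\"older's inequality in the time direction gives $z_D(\prod_iP^{(i)}_{F_i})\leq\prod_i[F_i]_\nu$. Subadditivity follows by expanding $\prod_i(P^{(i)}_F+P^{(i)}_{F'})$. The last claim in (a) follows from the inequality of the means. Part (b) is \eqref{split}.

For (c) it suffices to show that inserting $P_A$ at any nonempty set of the $\nu$ times gives $z_D\leq[A]$. The corresponding trace is $\Tr\prod_iV_A^{1/2}M^{s_i}V_A^{1/2}$, with $\sum s_i=\nu$ and $0\leq V_A\leq1$. Jensen's trace inequality gives $\Tr(V_A^{1/2}M^sV_A^{1/2})^{\nu/s}\leq\Tr V_AM^\nu$, and H\"older's inequality completes the bound. For (d), the dissemination from $D$ implies the dissemination from the larger rectangle.
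\end{proof}

The next lemma says that an observable with a small double commutator may be spread over several times.

\begin{lemma}\label{slow}
Let $X=\sum_ih_iF_i(n')$, where $|F_i|\leq1$ and $|h_i|\leq h\leq\frac12$. Suppose that the $F_i$ depend on disjoint sets, with $v$ sites in all, and that changing one variable changes $F_i$ by at most $b$. With $\Gamma=C(\sum_ih_i^2+\beta bh^2v)$ we have
\[
\EE e^X\leq e^\Gamma Z^{-1}\Tr e^{-\beta H+\hat X},\qquad[e^X]\leq e^\Gamma[e^{X/N}]_N^N.
\]
\end{lemma}

\begin{proof}
Since $1+t\leq e^t\leq e^{t^2}(1+t)$ for $|t|\leq\frac12$, each of $\widehat{e^X}$ and $e^{\hat X}$ is at most $e^{\sum h_i^2}$ times the other.

The product $e^{\hat X}e^{-\beta H}$ is the time-ordered exponential of $\hat X-\beta e^{s\hat X}He^{-s\hat X}$ over $0\leq s\leq1$. The Hermitian part of $e^{s\hat X}He^{-s\hat X}$ is $\cosh(s\operatorname{ad}\hat X)H$. An edge term of $H$ meets at most two of the $\hat F_i$, and its commutator with each has norm at most $Cb$. So this Hermitian part differs from $H$ by at most $Cbh^2v$ in norm. The first claim now follows from \eqref{holder}.

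For the second, apply the first to the sum of the reflected copies of $X$. Then use the Golden--Thompson inequality in the form $\Tr e^{-\beta H+\hat X}\leq\Tr(e^{-\beta H/N}e^{\hat X/N})^N$, and compare $e^{\hat X/N}$ with $\widehat{e^{X/N}}$.
\end{proof}

\subsection{An infrared bound for nonlinear functions}

A \emph{cell} is a rectangle of width two. A \emph{cut function} is a real function of the variables $n$ in a cell that changes sign when the two columns are exchanged.

\begin{proposition}\label{IRB}
If $u$ is a cut function with $|u|\leq1$, then $[1+u]_\nu\leq[1+u^2]_\nu$, both weights being taken in its cell.
\end{proposition}

\begin{proof}
The copies of the cell are centred on every second cut. Let $T=T(1)=T^*$ belong to the strip of width two between such cuts. For an edge $y$ of the cut, let $b_y=(b_y^1,b_y^3)$ be the annihilation operators of the function $(2\delta)^{-1}1_{[-\delta,\delta]}$. Thus $[b^a_y,b^{a*}_y]=1/(2\delta)$.

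By the definition of $T(P)$, inserting $m$ at the left end of $y$ amounts to applying $b_y$, and inserting it at the right end amounts to applying $b_y^*$. A polynomial in these variables therefore acts in \eqref{transfer} as its normal-ordered version. With $n$ and $\tilde n$ the data in the two columns, $P_u$ acts as
\[
U=\av u(n,\tilde n)W(n,\tilde n),\qquad W(n,\tilde n)=\prod_y(1+\delta\tilde n_y\cdot b_y^*)(1+\delta n_y\cdot b_y).
\]
Since $W(n,\tilde n)^*=W(\tilde n,n)$, we have $U^*=-U$. The operators $V_\pm=(1\pm U/2,\ U/2)$ from $\mathcal F$ to $\mathcal F\oplus\mathcal F$ satisfy
\[
V_-^*V_+=1+U,\qquad V_\pm^*V_\pm=1-U^2/2.
\]
Different cells on the cut, and different measurement times, involve orthogonal modes. Let $\mathbf V_\pm$ and $\mathbf C$ be the tensor products of the $V_\pm$ and of the $1-U^2/2$ over all of them. The cuts carry $\mathbf V_-^*\mathbf V_+$ and its adjoint alternately. By H\"older's inequality, the trace that defines $[1+u]_\nu$ is
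\begin{equation}\label{unitary}
\Tr\big((\mathbf V_+T\mathbf V_+^*)(\mathbf V_-T\mathbf V_-^*)\big)^{L/4}\leq\Tr(T\mathbf C)^{L/2}.
\end{equation}

It remains to interpret the right side. Using two copies of the data,
\[
1-U^2/2=\av\,(1-u_1u_2/2)\,W(n_1,\tilde n_1)W(n_2,\tilde n_2),\qquad u_i=u(n_i,\tilde n_i).
\]
After normal ordering, the product of the two $W$'s corresponds on each edge to the insertion
\[
(1+\delta\tilde n_1\cdot\tilde m)\Big((1+\delta n_1\cdot m)(1+\delta\tilde n_2\cdot\tilde m)+\tfrac\delta2\,n_1\cdot\tilde n_2\Big)(1+\delta n_2\cdot m),
\]
where $m$ and $\tilde m$ belong to the two ends. Lemma \ref{positive} applies to these insertions, so they define a positive map from functions of both copies to operators. Averaging out either copy returns the original map $F\mapsto K_F$. Finally,
\[
0\leq\prod_{\rm cells}(1-u_1u_2/2)\leq\prod_{\rm cells}\sqrt{(1+u_1^2)(1+u_2^2)}\leq\tfrac12\prod_{\rm cells}(1+u_1^2)+\tfrac12\prod_{\rm cells}(1+u_2^2).
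\]
The operator at each measurement time therefore lies between $0$ and $K_{(1+u^2)^\#}$. Hence \eqref{unitary} is at most the trace that defines $[1+u^2]_\nu$.
\end{proof}

Call a cut function $u$ \emph{$(\gamma,\tau)$-controlled} if $|\tau u|\leq\frac18$ and, in its cell,
\[
[1+32g^2u^2]_\nu\leq e^{\gamma g^2}\qquad\text{for }|g|\leq\tau,\ \nu\in\{1,N\}.
\]

\begin{corollary}\label{control}
\begin{description}
\item[(a)] Let $u$ be $(\gamma,\tau)$-controlled. Average its translates over $J$ cells stacked vertically, and let $\bar u$ be any convex combination of vertical translates of this average. Let $\bar u(x)$ be the translate of $\bar u$ by $xe_1$. If $|t_x|\leq\tau J$, then
\[
\Big[\exp\sum_xt_x\bar u(x)\Big]_\nu\leq\exp\Big(\frac\gamma J\sum_xt_x^2\Big).
\]
\item[(b)] Suppose that $|u|\leq\min(2\pi,|w_1|+|w_2|)$, where the $w_i$ are functions on the cell with $[e^{tw_i}]_\nu\leq e^{\gamma t^2}$ for $|t|\leq1$. Then $u$ is $(256\gamma,\frac1{51})$-controlled.
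\item[(c)] Suppose that $|u|\leq2\pi$ and the cell has height $2s$. Place $s$ translates side by side to form a square. If the event that one of them is nonzero has weight at most $\alpha$ in this square, then $u$ is $(C2^N\alpha,cs^{-1/2})$-controlled.
\end{description}
\end{corollary}

\begin{proof}
(a) By Lemma \ref{weights}(a) it suffices to treat the average itself. Each cell then has a coefficient $g=t_x/J$, and
\[
e^{gu}\leq(1+4gu)^{1/4}(1+32g^2u^2)^{1/4}.
\]
Use Lemma \ref{weights}(a) to separate the two kinds of factor and the two parities of $x$. In each of the four products the cells are disjoint. Now apply Lemma \ref{weights}(b) and Proposition \ref{IRB}.

(b) Use $1+32g^2u^2\leq\frac12(\cosh16gw_1+\cosh16gw_2)$.

(c) Call the event $A$. The product of the $s$ translates of $1+32g^2u^2$ has the same dissemination as one of them, so its weight is $[1+32g^2u^2]_\nu^s$. For $|g|\leq cs^{-1/2}$ this product is at most $1+Csg^2A$. Apply Lemma \ref{weights}(c).
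\end{proof}

The mean of $u$ over $r$ consecutive vertical translates has the form required in (a) whenever the height of the cell divides $r$. In that case $J$ is the quotient.

\section{Local order}\label{sec local}

We need the theorem of \cite{KLS} for all states of low energy. Let $E_0$ be the ground state energy. For a square $Q$ put $M_Q^2=\sum_{a}(|Q|^{-1}\sum_{x\in Q}\sigma^a_x)^2$.

\begin{lemma}\label{ground}
For every $R$ there is $\epsilon>0$ such that the following holds for large $L$. In any state of energy at most $E_0+\epsilon L^2$, the expectation of $M_Q^2$, averaged over a tiling by squares of side $R$, is at least $\frac1{25}$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\epsilon\to0$ and $L\to\infty$. Average them over the lattice symmetries and the rotations about the second spin axis, and let $\omega$ be a limit state. Let $\mu$ be the spectral measure of $\omega(\sigma^1_0\sigma^1_x)$. A very large square is a union of tiles up to a negligible boundary, so convexity gives $\mu(\{0\})\leq\frac1{50}$.

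Let $e=\omega(\sigma^1_0\sigma^1_{e_1})$ and $e'=\omega(\sigma^2_0\sigma^2_{e_1})$. The energy per site, $-4e$, is minimal. Comparison with a product state gives $e\geq\frac12$. Rotations on the two sublattices produce states with energy $-2(e\pm e')$ per site, so $|e'|\leq e$.

Let $f$ and $g_0$ be real, even and finitely supported, and put $g=-\Delta g_0$. Let $A_x=\sigma^1(f(\cdot-x))$. In the finite system, perform the measurement with outcomes $\xi_x=\pm1$ and Kraus operators $\prod_x\sqrt{(1+t\xi_xA_x)/2}$, for small $t$. It raises the mean energy per site by $\frac{t^2}8\langle[A_0,[H,A_0]]\rangle+O(t^4)$, uniformly in $L$.

Letting $\beta\to\infty$ in \eqref{GD} gives $\sigma^1(h)\leq H-E_0+\frac12\mathcal D(h)$. Apply this in the state conditioned on $\xi$, with $h=t\sum_x\xi_xg(\cdot-x)$, and average over $\xi$. The mean of $\xi_x\xi_y$ is $O(t^2)$ for $x\neq y$. Dividing by $t^2L^2$, and letting $L\to\infty$ and then $t\to0$, we find
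\[
\omega\big(\sigma^1(f)\sigma^1(g)\big)\leq\tfrac18\omega\big([A_0,[H,A_0]]\big)+\tfrac12\mathcal D(g).
\]
With $\gamma_k=\frac12(\cos k_1+\cos k_2)$ and $\dd k$ normalised, this reads
\[
\int\hat f\hat g\,\dd\mu\leq\int\Big(2(e-e'\gamma_k)\hat f^2+\frac{\hat g^2}{8(1-\gamma_k)}\Big)\dd k.
\]
By approximation it holds for continuous even $\hat f,\hat g$ vanishing near $0$. Optimising $\hat f/\hat g$ gives $\dd\mu\leq\sqrt{(e-e'\gamma_k)/(1-\gamma_k)}\,\dd k$ away from $0$. Therefore
\[
e=\int\gamma_k\,\dd\mu\leq\mu(\{0\})+I_2\sqrt e,\qquad I_2=\int(\gamma_k)_+\sqrt{\frac{1+\gamma_k}{1-\gamma_k}}\,\dd k.
\]
Since $I_2<0.66$ \cite{KLS} and $e\geq\frac12$, we get $\mu(\{0\})>0.03$, a contradiction.
\end{proof}

Let $\ell_0$ be the power of two in $(\beta^2/2,\beta^2]$. Write $\bar n(S)$ and $\bar n'(S)$ for averages over a set $S$. Segments are horizontal or vertical.

\begin{lemma}\label{linear}
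Let $r\leq\ell_0$ and let $D$ be a square of side at most $20r$. Let each of $S,S'\subset D$ be a segment of length $r$ or a square of side $r$ or $2r$. Then, in $D$,
\[
\big[\,|\bar n(S)-\bar n'(S')|>r^{-1/8}\big]\leq Ce^{-r^{1/8}/2}.
\]
The same holds with $\bar n'(S)$ in place of $\bar n(S)$.
\end{lemma}

\begin{proof}
Let $n^a$ be the component of $n$ paired with $\sigma^a$. We claim that if $|f|,|f'|\leq1$, $\sum_x(f_x+f'_x)=0$ and $1\leq t_0\leq\beta$, then
\begin{equation}\label{lin}
\log\EE e^{(f,n^a)+(f',n'^a)}\leq\mathcal D(f+f')/t_0+Ct_0\big(\|f\|_2^2+\|f'\|_2^2\big).
\end{equation}
At one site, $\av e^{fn^a}(1+\delta n\cdot m)=e^{\delta fm^a/2}(1+q)$, where $q$ is a power series in $m^a$ with $\|q\|\leq Cf^2$. The same holds for $n'$. The expectation is thus that of a time-dependent field in direction $a$, together with an insertion in $\sigma^a$ alone of norm at most $\exp(C\|f\|_2^2+C\|f'\|_2^2)$.

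Write the field as $\bar h+\dot Y_t$. Here $\bar h=\delta(f+f')/(2t_0)$ on $[-\delta,t_0-\delta]$, both terms vanish outside this interval, and $|Y_t|\leq|f|+|f'|$. The function $Y$ jumps at $t=0$. Conjugation by $e^{\sigma^a(Y_t)}$ at time $t$ removes $\dot Y$ and does not affect the insertion. It changes the Hermitian part of $H$ by at most $C\|Y_t\|_2^2$. Now \eqref{holder} and \eqref{GD} give \eqref{lin}.

Take $f=r^{1/4}1_S/|S|$ and $f'=-r^{1/4}1_{S'}/|S'|$, extended by reflections, and $t_0=\sqrt r$. The uniform law on $S$ or $S'$ can be carried to that on $D$, one direction at a time, by a flow in $D$ of size $C/r$. So the right side of \eqref{lin} is at most $C$ per copy of $D$. The exponential Markov inequality, for both signs and both components, gives the result. The second case is the same, with both terms placed in $f'$.
\end{proof}

Put $m_0=\delta^2/400$ and $\eta=10^{-3}$. A point $p$ is \emph{$0$-good} if there is a vector $v$ with $|v|\geq m_0$ such that $\bar n(S)$ and $\bar n'(S)$ are within $\eta m_0/20$ of $v$ for every segment $S\subset B(p,4\ell_0)$ of length $\ell_0$. Otherwise it is \emph{$0$-bad}.

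\begin{proposition}\label{base}
For large $\beta$, the event that $p$ is $0$-bad has weight at most $\ell_0^{-1000}$ in $B(p,7\ell_0)$.
\end{proposition}

\begin{proof}
Take $v=\bar n'(Q_0)$, where $Q_0\ni p$ is a square of side $\ell_0$. By Lemma \ref{linear} and a union bound, only the event $|v|<m_0$ remains to be estimated.

Fix a large absolute power of two $R$. Let $Y$ be the average of $|\bar n'(Q)|^2$ over the $j=\ell_0^2/R^2$ squares $Q$ of side $R$ that tile $Q_0$. The operator associated with $|\bar n'(Q)|^2$ is at least $\frac{\delta^2}4M_Q^2$. Apply Lemma \ref{slow} to $X=-\beta^{-2}\sum_Q|\bar n'(Q)|^2$, summed over the tiling of the torus. By convexity, $\log(Z^{-1}\Tr e^{-\beta H+\hat X})$ is at most the expectation of $\hat X$ in the state proportional to $e^{-\beta H+\hat X}$. By the variational principle that state has energy at most $E_0+2L^2/\beta$, so Lemma \ref{ground} applies. We obtain
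\[
[e^{-\beta^{-2}jY}]\leq e^{-4m_0\beta^{-2}j+C\beta},\qquad\text{hence}\qquad[Y<2m_0]\leq e^{-c\beta^2}.
\]

Now let $r$ be a power of two with $R\leq r<\ell_0$. Call a dyadic square of side $2r$ uneven if its value of $\bar n'$ differs from that on one of its quarters by more than $r^{-1/8}$. Suppose that more than a fraction $1/r$ of these squares in $Q_0$ are uneven. Then at least $i=\lfloor\ell_0^2/4r^3\rfloor+1$ of them are. By Lemmas \ref{linear} and \ref{weights}(b), this event has weight at most
\[
(Cre^{-r^{1/8}/2})^i\leq e^{-ir^{1/8}/4}\leq\exp(-c\ell_0^{1/12}).
\]
Outside all these events, $|v|\geq Y-\sum_r(r^{-1/8}+2/r)\geq m_0$, provided $R$ is large enough.
\end{proof}

\section{Occurrence of the Kosterlitz--Thouless phase}\label{sec KT}

\subsection{Setting and results}

Let $\mathsf p(h)=\lim_{L\to\infty}L^{-2}\log Z(h)$ be the pressure in a real field $h$.

\begin{theorem}\label{thm}
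There is $\beta_0<\infty$ such that the following hold for $\beta\geq\beta_0$, with $L\to\infty$ through all even integers.
\begin{description}
\item[(a)] $\liminf_L\mathcal S_L(R)\geq1$ for every $R\geq0$.
\item[(b)] $\liminf_L\langle\sigma^1_0\sigma^1_{Re_1}\rangle\geq1/(24\beta R)$ for every odd $R\geq1$.
\item[(c)] $\mathsf p(h)-\mathsf p(0)\geq c|h|^{4/3}$ for $|h|\leq1$.
\end{description}
\end{theorem}

The proof uses the scales
\[
\log_2\ell_{k+1}=\lfloor\tfrac74\log_2\ell_k\rfloor,\qquad d_k=\lfloor\tfrac1{100}\log_2\ell_k\rfloor,\qquad\mu_k=4^{d_k}.
\]
Throughout, $\beta$ is large. All conditions on $\beta$, and all $o(1)$ terms, are uniform in $k$. In particular $\ell_k^{1/100}\leq\mu_k\leq\ell_k^{1/50}$. The \emph{test radii} at level $k$ are the numbers $r=4^i\ell_k$ in two families, $d_k<i\leq2d_k$ and $3d_k<i\leq4d_k$.

\subsection{Phases on all scales}

Let $I$ be an interval of $\ell_{k+1}$ integers and let $\psi:I\to\RR/2\pi\ZZ$. An \emph{unwinding} of $\psi$ is a function $\varphi:I\to\RR$, together with a possibly empty interval of at most $50\ell_k$ points called the \emph{gap}, such that:
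\begin{description}
\item[(U1)] Outside the gap, $\varphi\equiv\psi$ modulo $2\pi$ and neighbouring values differ by at most $1$.
\item[(U2)] $\max\varphi-\min\varphi\leq\ell_k^{0.6}$.
\item[(U3)] Let $y\in I$ be at distance at least $2\mu_k^4\ell_k$ from both ends. In each family, for more than half of the radii $r$, the means of $\varphi$ over $y+[r,2r)$ and $y+[-2r,-r)$ differ by less than $\pi$.
\end{description}

\begin{lemma}\label{unique}
The means of two unwindings of $\psi$ agree modulo $2\pi$ up to an error $\ell_k^{-1/20}$.
\end{lemma}

\begin{proof}
Drop the index $k$. By (U1), $\varphi-\varphi'$ is a constant multiple of $2\pi$ on each component of the complement of the two gaps. Let $I'$ be $I$ with $3\mu^4\ell$ points removed at each end. At any $y\in I'$, each family contains a radius that passes the test (U3) for both functions.

Suppose that a gap is empty or that the gaps are more than $3\mu^2\ell$ apart. For each gap meeting $I'$, take $y\in I'$ in that gap and use the first family. The two test intervals lie in the adjacent components, so the constants on these are equal. Otherwise both gaps lie in one interval of length $4\mu^2\ell$. If this interval meets $I'$, the second family shows that the constants on its two sides are equal.

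Thus $\varphi-\varphi'$ equals one multiple of $2\pi$ outside a set of at most $7\mu^4\ell$ points. By (U2) the error in the mean is at most $14\mu^4\ell^{1.6}/\ell_{k+1}\leq28\ell^{-0.07}$.
\end{proof}

We now define angles $\Theta^v_k(p)$ for $p=(x,y)$. Let $I_k(p)=\{x\}\times(y-\ell_k/2,\,y+\ell_k/2]$. Let $\Theta^v_0(p)$ be the argument of $\bar n(I_0(p))$, or that of $n_p$ if this average vanishes. Let $\Theta^v_{k+1}(p)$ be the mean of an unwinding of $\Theta^v_k$ on $I_{k+1}(p)$, using one with empty gap whenever possible. If there is no unwinding, put $\Theta^v_{k+1}(p)=\Theta^v_k(p)$. We select unwindings by a fixed rule that commutes with translations and with $\psi\mapsto\psi+\pi$.

Then $\Theta^v_k(p)$ depends only on the variables $n$ in the column of $p$ at distance less than $\ell_k$. It changes by $\pi$ under $n\mapsto-n$. Exchanging the two coordinates defines $\Theta^h_k$, which depends on a row.

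Let $u_k(p)\in[-\pi,\pi]$ represent $\Theta^v_k(p+e_1)-\Theta^v_k(p)$. We choose between $\pm\pi$ so that $u_k$ is a cut function, on a cell of height $2\ell_k$. Let $a^v_k$ denote averaging over $I_k(p)$, and put $A^v_k=a^v_k\cdots a^v_1$, with $A_0^v$ the identity. Define $a^h_k$ and $A^h_k$ likewise. We split
\begin{equation}
u_k=\tilde u_k+\rho_k,\qquad\tilde u_k=a^v_ku_{k-1}\quad(k\geq1).
\end{equation}
For $k=0$ we set $\tilde u_0=u_0$ if both segment averages have length at least $m_0/2$, and $\tilde u_0=0$ otherwise. These are cut functions on the same cell as $u_k$, and $|\rho_k|\leq2\pi$. Iteration gives
\begin{equation}\label{decomp}
\tilde u_k=A^v_k\tilde u_0+\sum_{j<k}a^v_k\cdots a^v_{j+1}\rho_j.
\end{equation}

Suppose that $k$-good points have been defined. Let $Q$ be a square whose side $r$ is a test radius, and let $Q^+$ be its $r/8$-neighbourhood. Let $w(x)$ be the mean of $u_k(x,y)$ over the rows $y$ of $Q$. Call $Q$ \emph{rough} if all points of $Q^+$ are $k$-good and either $|\sum_{x_1\leq x<x_2}w(x)|>\frac1{50}$ for two columns $x_1,x_2$ of $Q^+$, or the same holds with the coordinates exchanged. The \emph{ring} of radius $r$ about $q$ consists of the twelve squares of side $r$ that tile $q+([-2r,2r)^2\setminus[-r,r)^2)$.

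A point $p$ is \emph{$(k+1)$-bad} if one of the following holds, and \emph{$(k+1)$-good} otherwise.
\begin{description}
\item[(B1)] $B(p,6\ell_{k+1})$ contains two $k$-bad points more than $20\ell_k$ apart.
\item[(B2)] For some $q\in B(p,5\ell_{k+1})$ and one of the two families, at least a third of the rings about $q$ contain a rough square.
\item[(B3)] The sum of $u_k$ along some horizontal segment in $B(p,6\ell_{k+1})$ exceeds $\ell_k^{0.55}$ in modulus, or the same holds with the coordinates exchanged.
\end{description}
By induction, whether $p$ is $k$-bad is determined in $B(p,7\ell_k)$. Whether $Q$ is rough is determined in its $r/4$-neighbourhood. The weights of these events are taken in these squares.

The next lemma is deterministic.

\begin{lemma}\label{lifts}
There are numbers $\eta_k\leq\eta$ such that the following hold when $p$ is $k$-good.
\begin{description}
\item[(a)] On $B(p,\ell_k)$ the fields $\Theta^v_k,\Theta^h_k$ have real lifts $\Phi^v,\Phi^h$ that change by at most $\eta_k$ along each edge and satisfy $|A^h_k\Phi^v(p)-A^v_k\Phi^h(p)|\leq\eta_k$.
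\item[(b)] If $n$ is replaced by any configuration that differs from $n'$ at no more than $\beta^{3/2}$ sites, then $\Theta^v_k(p)$ and $\Theta^h_k(p)$ change by at most $\eta_k$.
\item[(c)] $\rho_k(p)=0$ if $k=0$, or if all points of $B(p,5\ell_k)$ are $(k-1)$-good.
\end{description}
\end{lemma}

\begin{proof}
For $k=0$ the claims follow from the definition, with $\eta_0=\eta/2$, because $\beta^{3/2}=o(\ell_0)$. Assume them at level $k$, write $\ell=\ell_k$, and let $p$ be $(k+1)$-good.

\emph{Lifts on good regions.} Consider a rectangle of $k$-good points, or the universal cover of a rectangular annulus of such points. By (a), both fields have lifts there with increments at most $\eta_k$. At distance more than $\ell$ from the boundary, $A^h_k\Phi^v-A^v_k\Phi^h$ is within $\eta_k$ of $2\pi\ZZ$, and it changes by at most $2\eta_k$ along an edge. After adding a constant to $\Phi^h$ we therefore have, at all such points,
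\begin{equation}\label{rowcol}
|A^h_k\Phi^v-A^v_k\Phi^h|\leq\eta_k.
\end{equation}
Let $Q$ be a square that is not rough, with $Q^+$ in the region. Its \emph{line means} are the means of $\Phi^v(x,\cdot)$ over the rows of $Q$, for columns $x$ of $Q^+$, and the transposed means of $\Phi^h$. Averaging \eqref{rowcol} over $Q$ shows that any two line means differ by at most $\frac2{50}+\eta<\frac1{20}$. Adjacent squares of a ring have a line in common. So along a ring of such squares the line means change by at most $\frac{12}{20}$ in total.

\emph{The defect is neutral.} If $B(p,5\ell_{k+1})$ contains no $k$-bad point, lifts exist on it. Otherwise let $q$ be such a point. Since (B1) fails, the annulus $B(p,6\ell_{k+1})\setminus B(q,20\ell)$ consists of $k$-good points. Since (B2) fails, some ring about $q$ has no rough square. Going once round this ring changes each lift by a multiple of $2\pi$ of modulus at most $\frac{12}{20}$. The lifts are therefore single-valued on the annulus.

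\emph{The lifts are unwindings.} Let $D$ be $B(p,4\ell_{k+1})$ with the hole $B(q,21\ell)$ removed, if there is one. Since (B3) fails, $\Phi^v$ changes by at most $\ell^{0.55}$ along horizontal segments of good points, and $\Phi^h$ does so along vertical ones. With \eqref{rowcol} this gives $|\Phi^v-\Phi^h|\leq3\ell^{0.55}$ on $D$. Any two points of $D$ are joined within $D$ by at most four segments. So all values of both lifts on $D$ lie in an interval of length $C\ell^{0.55}$. Redefine both lifts in the hole to be a constant from this interval.

For $p'\in B(p,2\ell_{k+1})$, the restriction of $\Phi^v$ to $I_{k+1}(p')$ is an unwinding, whose gap is the part in the hole. Indeed (U1) and (U2) are clear. For (U3), note that the two test intervals are lines of squares in the ring of radius $r$ about the test point. In each family, at most one ring has a square $Q$ with $Q^+$ meeting the hole, and fewer than $d_k/3$ rings contain a rough square. For all other radii the two means differ by at most $\frac{12}{20}$. The same applies to $\Phi^h$.

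\emph{Conclusion.} By Lemma \ref{unique}, $\Theta^v_{k+1}$ and $\Theta^h_{k+1}$ have lifts within $\ell^{-1/20}$ of $a^v_{k+1}\Phi^v$ and $a^h_{k+1}\Phi^h$. Points within $C\ell$ of the hole affect these averages by at most $C\ell^{1.55}/\ell_{k+1}\leq\ell^{-1/20}$. Averaging the bound on increments, and applying $a^h_{k+1}a^v_{k+1}$ to \eqref{rowcol}, gives (a) with $\eta_{k+1}=\eta_k+4\ell_k^{-1/20}$. These numbers stay below $\eta$.

For a configuration as in (b), the level $k$ angles on $D$ move by at most $\eta_k$. Moving the lifts accordingly preserves (U1)--(U3), so (b) follows from Lemma \ref{unique}. In case (c) there is no hole. An unwinding with empty gap is unique up to a multiple of $2\pi$, so $\Theta^v_{k+1}\equiv a^v_{k+1}\Phi^v$ at $p$ and at $p+e_1$. Hence $u_{k+1}(p)=a^v_{k+1}u_k(p)$.
\end{proof}

\subsection{Bad points are rare}

We shall prove by induction that
\begin{equation}\label{rare}
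[\,p\text{ is }j\text{-bad}\,]\leq\ell_j^{-1000}.
\end{equation}
The point of the next lemma is that its constant does not grow with $k$.

\begin{lemma}\label{stiff}
Suppose that \eqref{rare} holds for $j\leq k$, and that $\beta$ is large depending on $N$. Then $[\rho_k(p)\neq0]\leq\ell_k^{-500}$ in $B(p,7\ell_k)$, and
\begin{equation}\label{stiffu}
\Big[\exp\sum_xt_xu_k(x,y)\Big]_\nu\leq\exp\Big(\frac C{\ell_k}\sum_xt_x^2\Big)\qquad\text{if }|t_x|\leq\ell_k^{-0.52}.
\end{equation}
If $r$ is a test radius at level $k$ and $\tilde w(x)$ is the mean of $\tilde u_k(x,y)$ over $r$ consecutive rows, then
\begin{equation}\label{stiffw}
\Big[\exp\sum_xt_x\tilde w(x)\Big]_\nu\leq\exp\Big(\frac Cr\sum_xt_x^2\Big)\qquad\text{if }|t_x|\leq\sqrt{\mu_k}.
\end{equation}
Each of the last two weights is taken in the smallest rectangle containing the cells involved.
\end{lemma}

\begin{proof}
Let $j\leq k$. Lemma \ref{lifts}(c), \eqref{rare} and $\ell_{j-1}\geq\ell_j^{4/7}$ give $[\rho_j(p)\neq0]\leq\ell_j^{-500}$. By a union bound and Lemma \ref{weights}(d), the hypothesis of Corollary \ref{control}(c) holds with $\alpha=\ell_j^{-6}$. So $\rho_j$ is $(\ell_j^{-3},c\ell_j^{-1/2})$-controlled.

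The cut function $n^a_{p+e_1}-n^a_p$ is $(128,\frac1{16})$-controlled, because it is bounded by $2$. By Corollary \ref{control}(a), its mean $w_a$ over $I_0(p)$ satisfies $[e^{tw_a}]_\nu\leq e^{128t^2/\ell_0}$ for $|t|\leq\ell_0/16$. Also $|\tilde u_0|\leq C(|w_1|+|w_3|)$. By Corollary \ref{control}(b), $\tilde u_0$ is $(C/\ell_0,\frac1{51})$-controlled.

For \eqref{stiffw}, insert \eqref{decomp} and use Lemma \ref{weights}(a), with exponent $\frac12$ for $\tilde u_0$ and $2^{-j-2}$ for $\rho_j$. Corollary \ref{control}(a) applies to the term of level $j$ with $J=r/(2\ell_j)$. The resulting coefficient of $\sum t_x^2$ is at most
\[
\frac Cr+\sum_{j<k}2^{j+2}\ell_j^{-3}\frac{2\ell_j}r\leq\frac Cr.
\]
The conditions on $t_x$ are $|t_x|\leq cr/\ell_0$ and $2^{j+2}|t_x|\leq cr\ell_j^{-3/2}$. They hold because $r\geq\mu_k\ell_k$ and $\ell_k\geq\frac12\ell_j^{7/4}$ for $j<k$.

For \eqref{stiffu} argue in the same way, with the extra term $\rho_k$. Take $J=\ell_k/(2\ell_j)$ at levels $j<k$ and $J=1$ at level $k$. All the conditions then follow from $2^{k+2}\ell_k^{-0.52}\leq c\ell_k^{-1/2}$.
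\end{proof}

The constant in \eqref{stiffw} is not small. We gain a small constant by spreading the observable over $N$ times.

\begin{lemma}\label{rough}
For every $p_0>0$ there are $N$ and $\beta_0$ with the following property. If $\beta\geq\beta_0$ and \eqref{rare} holds for $j\leq k$, then $[\,Q\text{ is rough}\,]\leq p_0$ for every square $Q$ whose side $r$ is a test radius at level $k$.
\end{lemma}

\begin{proof}
By symmetry it suffices to bound the weight of the condition on columns by $p_0/2$. Let $\mathcal G$ be the event that all points of $Q^+$ are $k$-good and $\rho_k$ vanishes on $Q^+$. Then $[\mathcal G^c]\leq Cr^2\ell_k^{-500}=o(1)$. On $\mathcal G$, let $\phi(x)$ be the mean of a lift $\Phi^v(x,\cdot)$ over the rows of $Q$. Then $\phi(x+1)-\phi(x)=w(x)=\tilde w(x)$.

\emph{Short distances.} For $i_0\leq i\leq\log_2r$, divide the columns of $Q^+$ into dyadic intervals of length $2^{-i}r$. Use \eqref{stiffw} with $t=\min(2^{i/2},\sqrt{\mu_k})$. The event that $|\sum\tilde w|>i^{-2}$ over one of these intervals, for some $i$, has weight at most
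\[
C\sum_{i\geq i_0}2^ie^{-2^{i/2}/i^2}+Cr\,e^{-\sqrt{\mu_k}/(\log_2r)^2}.
\]
The last term is $o(1)$. Fix $i_0$, independently of $N$, so that the first term is at most $p_0/8$ and $2\sum_{i\geq i_0}i^{-2}\leq\eta$. Call the intervals of length $2^{-i_0}r$ \emph{groups}. On $\mathcal G$ and outside the above event, $\phi$ varies by at most $\eta$ within each group.

\emph{Long distances.} For arbitrary data in column $x$, lift $\Theta^v_k(x,\cdot)$ over the rows of $Q$ by taking increments in $(-\pi,\pi]$. Let $F_x$ be the cosine of the mean of this lift. On $\mathcal G$ we have $F_x(n)=\cos\phi(x)$. With $d_H$ the Hamming distance, put
\[
F'_x(n')=\min_{n''}\big(F_x(n'')+2\beta^{-3/2}d_H(n',n'')\big).
\]
Then $|F'_x|\leq1$, and one variable changes $F'_x$ by at most $2\beta^{-3/2}$. The minimum is attained within distance $\beta^{3/2}$. So Lemma \ref{lifts}(b) gives $|F'_x-\cos\phi(x)|\leq\eta$ on $\mathcal G$.

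Fix two groups and put $\lambda=\sqrt N$. Let $X$ be $\lambda$ times the difference of the means of $F'_x$ over the two groups. In Lemma \ref{slow} we have $h=2^{i_0}\lambda/r$, $v\leq Cr^2$ and $b=2\beta^{-3/2}$. Hence $\Gamma=o(1)$ and
\begin{equation}\label{spread}
[e^X]\leq(1+o(1))\,[e^{X/N}]_N^N.
\end{equation}
Let $u(x)$ equal $F_{x+1}(n)-F_x(n)$ when this has modulus at most $|\tilde w(x)|$, and zero otherwise. This is a cut function. By \eqref{stiffw} and Corollary \ref{control}(b) it is $(C/r,\frac1{51})$-controlled. On $\mathcal G$ the truncation has no effect. Summation by parts then gives $X/N\leq2\eta\lambda/N+\sum_xt_xu(x)$, with at most $2r$ deterministic coefficients $|t_x|\leq1/\lambda$. Off $\mathcal G$ we use $X\leq2\lambda$. For $\lambda\geq51$, Corollary \ref{control}(a) and Lemma \ref{weights}(c) give
\[
[e^{X/N}]_N\leq e^{(2\eta\lambda+C)/N}+e^{2\lambda/N}[\mathcal G^c]^{1/N}.
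\]
With \eqref{spread} this yields $[e^X]\leq Ce^{2\eta\lambda}$ for large $\beta$.

On $\mathcal G$, if the means of $\cos\phi$ over the two groups differ by more than $5\eta$, then $|X|>3\eta\lambda$. This has weight at most $Ce^{-\eta\lambda}$. The same holds for $\sin\phi$. Choose $N$ so that the sum over all pairs of groups, $C4^{i_0}e^{-\eta\lambda}$, is at most $p_0/8$.

The exceptional events, including $\mathcal G^c$, have total weight at most $p_0/4+o(1)$. Outside them, $|e^{i\phi(x)}-e^{i\phi(x')}|\leq12\eta$ for all columns $x,x'$ of $Q^+$. The steps of $\phi$ are at most $\eta$, so $|\phi(x)-\phi(x')|\leq13\eta<\frac1{50}$.
\end{proof}

\begin{proposition}\label{induction}
There is $\beta_0$ such that for $\beta\geq\beta_0$ and every $j$, \eqref{rare} holds for all sufficiently large factorials $L$.
\end{proposition}

\begin{proof}
Fix $p_0$ by $2(12p_0)^{1/3}=2^{-400\cdot1003}$, and take $N$ from Lemma \ref{rough}. Level $0$ is Proposition \ref{base}. Assume \eqref{rare} up to level $k$.

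In (B1) the two events lie in disjoint squares. So (B1) has weight at most $C\ell_{k+1}^4\ell_k^{-2000}\leq C\ell_k^{-1993}$.

In (B2), choose $q$, the family, $\lceil d_k/3\rceil$ radii, and a rough square in each of these rings. The $r/4$-neighbourhood of the square of side $r$ lies beyond a line at distance $3r/4$ from $q$. The neighbourhoods of all smaller squares lie within $9r/16$ of $q$. Thus Lemma \ref{weights}(b) applies. Since $\ell_{k+1}\leq2^{400d_k}$, the weight of (B2) is at most
\[
C\ell_{k+1}^2\,2^{d_k}(12p_0)^{d_k/3}\leq C\ell_{k+1}^{-1001}.
\]

For (B3) use \eqref{stiffu} with $t_x=\pm\ell_k^{-0.52}$. The weight is at most $C\ell_{k+1}^3\exp(-\ell_k^{0.03})$.

The three bounds add up to less than $\ell_{k+1}^{-1000}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}\label{sec proof}

Fix $\beta\geq\beta_0$.

\textbf{\emph{Proof of (a) along factorials}}. Fix $k$ and let $L$ be a large factorial. By Proposition \ref{induction} and \eqref{stiffu}, $\EE\cosh(tu_k)\leq e^{Ct^2/\ell_k}$ for small $t$. Hence $\EE u_k^2\leq C/\ell_k$. Put
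\[
\kappa(j)=\EE\cos\big(\Theta^v_k(je_1)-\Theta^v_k(0)\big).
\]
Then $\kappa(1)\leq1$ and $\kappa(3)\geq1-C/\ell_k$. For $j\neq0$ we have $\kappa=c_{P,P}+c_{P',P'}$, where $P$ and $P'$ are the insertions of $\cos\Theta^v_k(0)$ and $\sin\Theta^v_k(0)$. By \eqref{CS}, $\kappa$ is log-convex along the odd integers. Therefore
\begin{equation}\label{lower}
\kappa(2j+1)\geq(1-C/\ell_k)^j,\qquad1\leq j<L/2.
\end{equation}
Both functions are odd under $n\mapsto-n$, so $P$ and $P'$ contain only monomials of odd degree. Their norms and degrees do not depend on $L$. Suppose that $\mathcal S_L(R)\leq\theta<1$ for infinitely many factorials $L$. For these $L$ and $2j+1\leq L/2$, Proposition \ref{loops}(b) and Lemma \ref{simon} give
\[
\kappa(2j+1)\leq C_k\,\theta^{\lfloor(2j+1)/(R+1)\rfloor},
\]
with $C_k$ independent of $j$ and $L$. Taking first $k$, then $j$ and then $L$ large contradicts \eqref{lower}.

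\textbf{\emph{Proof of (c)}}. Let $\mathcal M=\sum_{x\in B(0,2R)}\int_0^\beta\sigma^1_x(t)\dd t$. Each site occurs at most four times in $\sum_{R'<R}\mathcal S_L(R')$. So the first step and Proposition \ref{loops}(a) give $\liminf\langle\mathcal M^2\rangle\geq\beta R^3$ along factorials. All moments of $\mathcal M$ are nonnegative, and the odd ones vanish. The chessboard estimate for single sites gives
\[
1+\tfrac12h^2\langle\mathcal M^2\rangle\leq\langle e^{h\mathcal M}\rangle\leq\big(Z(h)/Z\big)^{(4R+1)^2/L^2}.
\]
Thus $\mathsf p(h)-\mathsf p(0)\geq(4R+1)^{-2}\log(1+\beta h^2R^3/2)$. Take $R=\lceil|h|^{-2/3}\rceil$.

\textbf{\emph{Proof of (a)}}. The function $Z(h)$ is even and of exponential type, and its zeros are imaginary. By Hadamard's theorem, $Z(h)=Z\prod_j(1+h^2/\alpha_j^2)$ with $\alpha_j$ real. Hence for real $h$,
\[
\log\frac{Z(h)}Z\leq h^2\sum_j\alpha_j^{-2}=\frac{h^2}2\,\beta L^2\sum_y\int_0^\beta G(0,0;y,t)\dd t.
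\]
If $\mathcal S_L(R)\leq\theta<1$ along any sequence of even $L\to\infty$, then Lemma \ref{simon} bounds the last sum uniformly along that sequence. This gives $\mathsf p(h)-\mathsf p(0)=O(h^2)$, which contradicts (c).

\textbf{\emph{Proof of (b)}}. Let $g(R)=\langle\sigma^1_0\sigma^1_{Re_1}\rangle$. Along the odd integers $g$ is log-convex and symmetric under $R\mapsto L-R$, so it is nonincreasing up to $L/2$. For odd $R$ and large $L$, \eqref{CS} then gives $G(0,0;y,t)\leq g(R)$ whenever $\|y\|\in\{R,R+1\}$. Therefore
\[
\mathcal S_L(R)\leq8(2R+1)\beta\,g(R)\leq24\beta R\,g(R),
\]
and (b) follows from (a).\qed

\end{document}
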